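# Stable solutions in convex domains with any number of maxima or singular points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cabré and Chanillo proved that a stable solution of $-\Delta u=f(u)$ in a uniformly convex planar domain has exactly one critical point. We show that this fails in every dimension $n\ge 8$. For the Gelfand nonlinearity $e^u$, and every other strictly convex nonlinearity of Gelfand type, the minimal solution can have any number of nondegenerate global maxima. We also show that in every dimension $n\ge10$ an extremal solution in a uniformly convex domain can have any finite number of singular points.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a smooth bounded domain, and consider
$$-\Delta u=\lambda f(u)\ \text{ in }\Omega,\qquad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1}$$
Call $f\in C^\infty([0,\infty))$ *admissible* if $f>0$, $f'\ge0$, $f''>0$ and $f(t)/t\to\infty$. Examples are $e^u$ and $(1+u)^p$ with $p>1$. A solution is *stable* if the first Dirichlet eigenvalue of $-\Delta-\lambda f'(u)$ is nonnegative, and *strictly stable* if it is positive. For $\lambda$ below a threshold $\lambda^*$ there is a minimal solution $u_\lambda$. The *extremal solution* is $u^*=\lim_{\lambda\uparrow\lambda^*}u_\lambda$.

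Must a stable solution in a convex domain have only one critical point? Must an unbounded extremal solution in a convex domain have only one singular point?

### Previous results

Cabré and Chanillo [CC] proved uniqueness of the critical point in uniformly convex planar domains, and in uniformly convex domains of revolution in higher dimensions. De Regibus, Grossi and Mukherjee [DGM] allowed vanishing curvature in the plane. Uniqueness in general convex domains is described as expected in [DG] and as an open problem in [EGG].

The known examples with many critical points [GG, DG, EGG] use nonconvex domains. Hamel, Nadirashvili and Sire [HNS] found solutions with nonconvex superlevel sets in convex domains, and Zhang [Z] recently did so for minimal solutions of (1). Zhang's examples are planar, so they have one critical point.

Cabré, Figalli, Ros-Oton and Serra [CFRS] proved that $u^*$ is bounded when $n\le9$. For $n\ge10$, Peng, Tao and Zou [PTZ] recently constructed, on every smooth bounded convex domain, a nonlinearity for which $u^*$ has exactly one singular point.

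### New results

Both questions have negative answers.

**Theorem A.** *Let $n\ge8$ and $k\ge1$, and let $f$ be admissible. There is a smooth, bounded, uniformly convex $\Omega\subset\mathbb R^n$ with $\lambda^*>1$ such that the minimal, strictly stable solution of (1) with $\lambda=1$ attains its maximum at exactly $k$ points. All these maxima are nondegenerate.*

In particular, the high superlevel sets have $k$ connected components.

**Theorem B.** *Let $n\ge10$ and $k\ge1$. There are a smooth, bounded, uniformly convex $\Omega\subset\mathbb R^n$, distinct points $p_1,\dots,p_k\in\Omega$ and an admissible nonlinearity such that $u^*$ is smooth away from the $p_i$ and, for some $c>0$,*
$$u^*(X)=-c\log|X-p_i|+O(1)\quad\text{near each }p_i .$$

The range of dimensions in Theorem B is optimal by [CFRS]. We do not decide whether Theorem A holds for $3\le n\le7$, or whether Theorem B holds with the nonlinearity $e^u$.

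### The idea

Gordon, Moroz and Nazarov [GMN] studied a Gelfand problem with a strong outward radial drift. Integrating it in divergence form, they found a small core that carries the central value of the solution but is invisible to its integral. A similar separation of core and bulk appears in our construction. Our drift is the term $\frac5r\partial_r$ in the Laplacian of $\mathbb R^6$.

In a thin domain of almost critical thickness, a regime also used in [Z], problem (1) reduces to
$$N[w]:=\Delta w+w^2=V.$$
The domain is convex when $V$ is convex. At a turning point of this equation, one can move the bulk of $w$ and gain convexity of $V$. A small core holds the central value fixed, at an arbitrarily small cost in convexity (Lemma 2). This produces a segment of maxima, which we perturb into $k$ points.

### Standard facts

We use the following facts for admissible $f$; see [CR, BV, D].

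* **(F1)** For $\lambda<\lambda^*$, the minimal solution is strictly stable and is the only stable classical solution. If (1) has a nonnegative classical supersolution, then $\lambda\le\lambda^*$ and the minimal solution lies below it.
* **(F2)** On an interval, $u^*$ is smooth and its linearization has first eigenvalue zero.
* **(F3)** [BV] If $u\in H_0^1(\Omega)$ is an unbounded stable weak solution of (1), then $\lambda=\lambda^*$ and $u=u^*$.

We also use two barrier estimates for a function $h\ge0$ on a ball $B_\varrho$.

* **(K)** (Keller–Osserman.) If $\Delta h\ge ch^p-B$ with $p>1$, then $h\le C(\varrho^{-2/(p-1)}+B^{1/p})$ on $B_{\varrho/2}$.
* **(E)** If $h\le C_0$, $|\mathbf b|\le C_0$ and $\Delta h+\mathbf b\cdot\nabla h\ge ch-B$, then $h\le C(B+e^{-c'\varrho})$ on $B_{\varrho/2}$.

Throughout, $\langle x\rangle=(1+|x|^2)^{1/2}$, and $c,C$ are positive constants that may change from line to line.

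## 2. A turning point in $\mathbb R^6$ and its core

In this section $x\in\mathbb R^6$ and $r=|x|$.

**Lemma 1.** *There is a smooth radial function $w_0=v-A\langle x\rangle$, with $A>0$, such that:*

1. *$v$ and $\nabla v$ tend to $0$ at infinity, and $|D^2v|\le C\langle x\rangle$;*
2. *$V_0:=N[w_0]$ satisfies $D^2V_0\ge I$;*
3. *$L_0:=\Delta+2w_0$ annihilates a positive radial function $\phi$ that decays exponentially together with its first two derivatives;*
4. *$-w_0'(r)\ge c\min(r,1)$.*

*Proof.* Fix $A$ so large that $V_*=A^2\langle x\rangle^2-A\Delta\langle x\rangle$ satisfies $D^2V_*\ge I$. For $w=v-A\langle x\rangle$, the equation $N[w]=V_*-b$ reads
$$-\Delta v+2A\langle x\rangle v=v^2+b. \tag{2}$$
Let $\mathcal S$ be the set of pairs $(b,v)$ such that $b\ge0$, $v$ is a radial solution of (2) vanishing at infinity, and $-\Delta-2w\ge0$ as a quadratic form. It contains $(0,0)$. The maximum principle gives $v\ge0$ on $\mathcal S$.

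We show that $\mathcal S$ is compact. Test (2) with $\chi^4$, for a fixed cutoff $\chi$. Young's inequality gives $b\le C$. Hence $(b-V_*)_+$ is uniformly bounded and supported in a fixed ball.

The function $w_+$ has compact support. Use $w_+^{3/2}$ in the quadratic form, and test the equation with $w_+^2$:
$$2\int w_+^4\le\frac94\int w_+|\nabla w|^2=\frac98\int w_+^2\,(w^2+b-V_*).$$
Thus $\|w_+\|_{L^4}\le C$. Since $-\Delta w_+\le w_+\cdot w_++C$ and $4>6/2$, Moser's estimate gives $w\le C$.

It follows that $-\Delta v+(A\langle x\rangle-C)v\le b$. Comparison outside a large ball gives $v\le C/\langle x\rangle$. So $\Delta v$ is uniformly bounded, and elliptic estimates give $\|v\|_{C^{1,1/2}}\le C$ and property 1. Hence $\mathcal S$ is compact in $\mathbb R\times C_0(\mathbb R^6)$.

Choose an element of $\mathcal S$ with maximal $b$, and call the corresponding function $w_0$. Property 2 holds. The operator $-L_0$ has discrete spectrum, and bounded solutions of $L_0h=0$ decay exponentially.

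Suppose the first eigenvalue of $-L_0$ were positive. The operator $(-\Delta+2A\langle x\rangle)^{-1}$ is compact from $L^\infty$ to $C_0$. The Fredholm alternative and the implicit function theorem would then give elements of $\mathcal S$ with larger $b$. So the first eigenvalue is zero, which proves property 3.

Finally, $L_0\partial_1w_0=\partial_1V_0>0$ on $\{x_1>0\}$. The bounded continuous function $p=(\partial_1w_0)_+\mathbf 1_{\{x_1>0\}}$ therefore satisfies $L_0p\ge0$ in distributions, with strict inequality on $\{p>0\}$. Testing with $\phi$ gives $p=0$. The strong maximum principle and Hopf's lemma give $w_0'<0$ for $r>0$ and $w_0''(0)<0$. Since $w_0'\to-A$, property 4 follows. ∎

Let $\mathcal B$ be the space of smooth radial functions $p$ such that $p$ and $L_0p$ are bounded in $C^2(\mathbb R^6)$. It contains $\phi$ and all radial test functions. By property 1 it also contains $\langle x\rangle^{-1}$, and $L_0\langle x\rangle^{-1}\to-2A$ at infinity.

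The next lemma is the main step. Its matrix is the Hessian in $(x,s)$, at $s=0$, of $N[w_0+s\xi+\frac12s^2\zeta]$, where $N$ acts in $x$ only.

**Lemma 2.** *There are $\xi,\zeta\in\mathcal B$ with $\xi(0)=\zeta(0)=0$ such that*
$$\begin{pmatrix}D^2V_0&\nabla L_0\xi\\ (\nabla L_0\xi)^T&2\xi^2+L_0\zeta\end{pmatrix}\ge cI\quad\text{on }\mathbb R^6. \tag{3}$$

*Proof.* For radial $\theta$ we have the divergence form
$$L_0(\phi\theta)=\frac{(r^5\phi^2\theta')'}{r^5\phi}. \tag{4}$$
Fix a smooth $\Theta:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For small $\rho>0$ put
$$\theta(r)=\Theta\Big(\frac{\log r}{\log\rho}\Big),\qquad \xi=\phi\theta,\qquad \eta=L_0\xi .$$
Then $\xi=0$ for $r\le\rho^2$ and $\xi=\phi$ for $r\ge\rho$. Also $|\theta^{(j)}|\le Cr^{-j}/|\log\rho|$ for $j=1,2,3$. Therefore
$$\int|\nabla\eta|^2\phi\le\frac{C}{|\log\rho|^2}\int_{\rho^2}^{\rho}r^{-6}\,r^5\,dr=\frac{C}{|\log\rho|}.$$
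This is where we need six dimensions. Since $\int\xi^2\phi\to\int\phi^3>0$ as $\rho\to0$, we can fix $\rho$, and then a small $\gamma>0$, so that
$$J:=2\xi^2-|\nabla\eta|^2-\gamma L_0\langle x\rangle^{-1}\quad\text{satisfies}\quad\int J\phi>0 .$$

At infinity $J\to2A\gamma>0$. So there is a smooth radial $q$ with $\inf q>0$, equal to $J$ outside a large ball, such that $\int(q-J)\phi=0$. By (4), the function
$$\zeta_0(r)=-\phi(r)\int_r^\infty\frac1{t^5\phi(t)^2}\int_0^t s^5\phi(s)\,(q-J)(s)\,ds\,dt$$
solves $L_0\zeta_0=q-J$. It is smooth and compactly supported.

Put $\zeta=\zeta_0-\gamma\langle x\rangle^{-1}+c_0\phi$, with $c_0\in\mathbb R$ chosen so that $\zeta(0)=0$. Then $2\xi^2+L_0\zeta=|\nabla\eta|^2+q$. The quadratic form of the matrix in (3), at $(e,t)\in\mathbb R^6\times\mathbb R$, is thus at least $|e+t\nabla\eta|^2+qt^2$. Since $\nabla\eta$ is bounded, (3) follows. ∎

## 3. A convex potential that produces $k$ maxima

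Let $m=n-7\ge1$, and write $s=(s_1,s')\in\mathbb R^m$. The variable $s'$ is absent when $n=8$.

### Leaving the turning point

Put
$$w_1=w_0-\tau\phi,\qquad L_1=\Delta+2w_1,\qquad V_1=N[w_1]=V_0+\tau^2\phi^2 .$$
Fix $\tau>0$ so small that (3) holds with $V_1,L_1$ in place of $V_0,L_0$, and that $w_1$ has property 4 of Lemma 1.

We have $L_1\phi=-2\tau\phi^2<0$. Both $L_1\langle x\rangle^{-1}$ and $L_11$ are bounded above by a negative constant near infinity. So for a small $\gamma>0$, the positive functions $\psi=\phi+\gamma\langle x\rangle^{-1}\in\mathcal B$ and $\Psi=\phi+\gamma$ satisfy
$$L_1\psi\le-c,\qquad L_1\Psi\le-c\quad\text{on }\mathbb R^6 .$$

### The profile

Let $\sigma>0$ be small, and choose distinct $b_1,\dots,b_k\in(-\sigma/4,\sigma/4)$. Let $\chi(s)$ be a cutoff equal to $1$ for $|s|\le2\sigma$ and to $0$ for $|s|\ge3\sigma$. Set
$$g(s)=-\chi(s)\Big(|s'|^2+\sigma^2\prod_{i=1}^k(s_1-b_i)^2\Big)-(1-\chi(s))\sigma^2,$$
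$$W=w_1+p,\qquad p(x,s)=\chi(s)\big(s_1\xi+\tfrac12s_1^2\zeta\big)+g(s)\psi .$$
Then
$$N_x[W]:=\Delta_xW+W^2=V_1+L_1p+p^2.$$
For $|s|\le2\sigma$, the Hessian of this function in $(x,s_1,s')$ is block diagonal up to an error $O(\sigma)$, uniformly in $x$. One block is the matrix (3) formed with $V_1,L_1$. The other is $(-2L_1\psi)I_{m-1}$. Moreover, for every $s$, the functions $p$ and $L_1p$ are $O(\sigma)$ in $C^2(\mathbb R^6)$.

We can therefore fix $\sigma$ so that the following hold.

* **(W1)** $D^2_{x,s}N_x[W]\ge cI$ for $|s|\le2\sigma$. For all $s$, we have $D_x^2N_x[W]\ge cI$, and the other second derivatives of $N_x[W]$ are bounded.
* **(W2)** $(\Delta_x+2W)\Psi\le-c$ and $-\partial_rW\ge c\min(r,1)$ everywhere.

Put $M=w_1(0)$. Because $\xi(0)=\zeta(0)=0$,
$$W(0,s)=M+g(s)\psi(0).$$
So $W$ attains its maximum $M$ exactly at the $k$ points $(0,b_ie_1)$, and these maxima are nondegenerate. Choose disjoint closed balls $D_i\subset\{|x|<1,\ |s|<\sigma/2\}$, centered at these points, on which $D^2W<0$.

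We add parameters that will be used to equalize the heights. Choose $g_i\in C_c^\infty(\mathbb R^m)$ equal to $\delta_{ij}/\psi(0)$ on the projection of $D_j$ to $\mathbb R^m$. Put
$$W_a=W+\psi(x)\sum_ia_ig_i(s),\qquad a\in[-a_0,a_0]^k .$$
For small $a_0>0$, each $W_a$ satisfies (W1) and (W2), and there is $\nu>0$ such that
$$D^2W_a\le-cI\ \text{ on }D_i,\qquad\max_{D_i}W_a=M+a_i,\qquad W_a\le M-\nu\ \text{ outside }\bigcup_i\operatorname{int}D_i. \tag{5}$$
All estimates in the rest of Sections 3 and 4 are uniform in $a$.

### The potential

By (W1), we can choose a smooth convex $\Pi(s)\ge0$, vanishing for $|s|\le\sigma$, such that $N_x[W_a]+\Pi$ has Hessian at least $cI$ everywhere. It suffices to make $D^2\Pi$ large on $\{|s|\ge2\sigma\}$.

For small $\delta>0$ and $y=(x,t)\in\mathbb R^6\times\mathbb R^m=\mathbb R^{n-1}$, define
$$\tilde w_a(y)=W_a(x,\delta t),\qquad V_a(y)=N[\tilde w_a](y)+\Pi(\delta t)+\delta^3 .$$
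From now on $N$ uses the full Laplacian in $y$.

**Lemma 3.** *For all small $\delta$ the following hold.*

1. *$D^2V_a\ge c\delta^2I$.*
2. *For all large $R$ there is a function $\bar w$, bounded with all its derivatives, such that $N[\bar w]\le V_a-\delta^3/2$. It equals $\tilde w_a$ for $|x|\le R$, and it is at most $M-\nu$ for $|x|\ge R$.*
3. *Every smooth solution $w\le\tilde w_a$ of $N[w]=V_a$ on $\mathbb R^{n-1}$ satisfies*
$$\|w(x,s/\delta)-W_a(x,s)\|_{C^2(D_i)}\le C_1\delta,$$
*with $C_1$ independent of $\delta$.*

*Proof.* 1. In the variables $(x,s)$, we have $V_a=N_x[W_a]+\Pi+\delta^2\Delta_sW_a+\delta^3$. The Hessian of $\Delta_sW_a$ is bounded.

2. Let $\chi_R(x)=\chi_1(x/R)$ be a cutoff equal to $0$ for $|x|\le R$ and to $1$ for $|x|\ge2R$. Put
$$\bar w=(1-\chi_R)\tilde w_a+\chi_R(M-\nu).$$
We have $\tilde w_a=O(\langle x\rangle)$, and $\nabla_x\tilde w_a$ is bounded. By convexity of the square,
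$$N[\bar w]\le(1-\chi_R)N[\tilde w_a]+\chi_R(M-\nu)^2+C/R .$$
Since $N[\tilde w_a]=V_0+O(1)\to\infty$ as $|x|\to\infty$, the right side is at most $N[\tilde w_a]+C/R$ for large $R$.

3. On $\{|t|<\sigma/\delta\}$, the difference $d=\tilde w_a-w\ge0$ solves
$$\Delta d+2\tilde w_ad=d^2-\delta^3 .$$
As $\tilde w_a$ is bounded above, $\Delta d\ge d^2/2-C$. By (K), $d\le C$ for $|t|\le\sigma/\delta-1$.

The function $\Psi$ lies between two positive constants. By (W2), $h=d/\Psi$ satisfies
$$\Delta h+2\nabla\log\Psi\cdot\nabla h\ge ch-C\delta^3 .$$
Apply (E) on balls of radius $\sigma/(4\delta)$. This gives $d\le C\delta^3$ for $|t|\le2\sigma/(3\delta)$. Interior estimates give $\|d\|_{C^2}\le C\delta^3$ on $\{|x|\le1,\ |t|\le\sigma/(2\delta)\}$. Changing from $t$ to $s=\delta t$ costs at most a factor $\delta^{-2}$. ∎

Fix $\delta$ so small that $2C_1\delta<a_0$, and that every function within $2C_1\delta$ of $W_a$ in $C^2(D_i)$ has negative definite Hessian there.

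## 4. Thin domains: proof of Theorem A

By (F2) and scaling, there are an interval $I=(-H,H)$ and even positive functions $U,\Phi$ on $I$, vanishing at $\pm H$, such that
$$-U''=f(U),\qquad\mathcal L\Phi=0,\qquad\text{where }\mathcal L=\partial_z^2+f'(U).$$
Extend $f$ to a smooth positive function on $\mathbb R$. Extend $U$ and $\Phi$ as solutions slightly beyond $\bar I$. Normalize $\Phi$, and define $\beta>0$, by
$$\frac12\int_If''(U)\Phi^3=\int_I\Phi^2=\beta\int_If(U)\Phi. \tag{6}$$

Write $X=(X',z)\in\mathbb R^{n-1}\times\mathbb R$ and $y=\varepsilon X'$. Define
$$\Omega_{\varepsilon,a}=\big\{X:\ z^2/H^2+\beta\varepsilon^4V_a(\varepsilon X')<1\big\}.$$
By Lemma 3, this domain is smooth, bounded and uniformly convex for small $\varepsilon$.

### Step 1. A supersolution

Fix a large $R$, take $\bar w$ from Lemma 3, and let $\mu>0$ be small. Let $Y(y,z)$ solve
$$\mathcal LY=-\Phi\,\Delta\bar w-\tfrac12f''(U)\Phi^2\bar w^2-\mu,\qquad Y(y,0)=Y_z(y,0)=0.$$
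Put $\bar u=U+\varepsilon^2\bar w\Phi+\varepsilon^4Y$. Then, uniformly in $y$,
$$\Delta_X\bar u+f(\bar u)=-\mu\varepsilon^4+O(\varepsilon^6).$$
For small $\varepsilon$, the function $\bar u$ is even and strictly concave in $z$.

For even $h$, Green's formula gives $\int_I\Phi\,\mathcal Lh=2|\Phi'(H)|\,h(H)$. Apply it to $Y$, and to $zU'$, which satisfies $\mathcal L(zU')=-2f(U)$. With (6), we get
$$\frac{Y(y,H)}{HU'(H)}=\frac\beta2\big(N[\bar w]+c_2\mu\big),\qquad c_2=\frac{\int_I\Phi}{\int_I\Phi^2}.$$
So the positive zero of $\bar u(y,\cdot)$ is
$$H\Big(1-\frac\beta2\varepsilon^4\big(N[\bar w]+c_2\mu\big)\Big)+O(\varepsilon^6).$$
In $\overline{\Omega}_{\varepsilon,a}$ we have $|z|\le H(1-\frac\beta2\varepsilon^4V_a)$. Take $c_2\mu=\delta^3/4$. By Lemma 3, $\bar u>0$ on $\overline{\Omega}_{\varepsilon,a}$ for small $\varepsilon$.

Thus $\bar u$ is a supersolution of (1) for some $\lambda>1$. By (F1), $\lambda^*>1$, and the minimal solution $u=u_{\varepsilon,a}$ at $\lambda=1$ satisfies
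$$u\le\bar u\le U(0)+\varepsilon^2\Phi(0)\,\bar w(y). \tag{7}$$
By minimality, $u$ is even in $z$.

### Step 2. The size of $u-U$

We claim that for each fixed $\varrho$,
$$|u-U(z)|\le C_\varrho\varepsilon^2\quad\text{for }|y|\le\varrho. \tag{8}$$
The upper bound follows from $u\le\bar u$.

For the lower bound, choose $\vartheta=1-C_\varrho\varepsilon^4$ so that $u(\vartheta X)$ is defined on $\overline B_{4\varrho/\varepsilon}\times\bar I$. Put $D=(U(z)-u(\vartheta X))_+$. This vanishes at $z=\pm H$. Since $f''>0$,
$$\Delta D+f'(U)D\ge cD^2-C\varepsilon^4\quad\text{where }D>0 .$$
Multiply by $D$, integrate in $z$, and use $-\mathcal L\ge0$. The function $b(X')=\int_ID^2\,dz$ satisfies, weakly,
$$\Delta b\ge cb^{3/2}-C\varepsilon^4b^{1/2}\ge c'b^{3/2}-C\varepsilon^6 .$$
By (K), $b\le C\varepsilon^4$ on $B_{2\varrho/\varepsilon}$. The local maximum estimate for the subsolution $D$, extended by zero, gives $D\le C\varepsilon^2$ on a slightly smaller cylinder. This proves (8).

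### Step 3. Compactness

Flatten the boundary by setting $\hat z=z(1-\beta\varepsilon^4V_a)^{-1/2}$, and write $u=U(\hat z)+\varepsilon^2v(y,\hat z)$. Then $v=0$ at $\hat z=\pm H$. By (8), $v$ is bounded. In this step, all bounds are uniform in $\varepsilon$ and locally uniform in $y$.

With $\mathcal L$ now acting in $\hat z$, the equation becomes
$$\varepsilon^2\Delta_yv+\mathcal Lv=\varepsilon^2\Big[\beta V_af(U)-v^2\!\int_0^1(1-\ell)f''(U+\ell\varepsilon^2v)\,d\ell+\varepsilon r_\varepsilon+\varepsilon^2\mathcal A_\varepsilon v\Big]. \tag{9}$$
Here $\mathcal A_\varepsilon$ is a second-order operator in $(X',\hat z)$. Its coefficients and $r_\varepsilon$ are functions of $(y,\hat z)$, bounded with all derivatives.

We show by induction that every derivative $\partial_y^\alpha v$ is bounded. Suppose this is known up to order $j$. Differentiate (9), and apply $W^{2,p}$ and Schauder estimates on unit cylinders in the variables $(X',\hat z)$. Proceeding order by order, we find that these derivatives are bounded in $C^{2,1/2}$ on such cylinders. Hence each $h=\partial^\alpha_yv$ with $|\alpha|\le j$ satisfies
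$$\varepsilon^2\Delta_yh+\mathcal Lh=O(\varepsilon^2).$$

Split $h=h_0(y)\Phi+h^\perp$, with $\int_Ih^\perp\Phi=0$. Projecting onto $\Phi$ gives $\Delta_yh_0=O(1)$, so $\nabla_yh_0$ is bounded.

The second eigenvalue of $-\mathcal L$ is positive. So $b=\int_I(h^\perp)^2$ satisfies $\Delta_{X'}b\ge cb-C\varepsilon^4$. By (E), $b\le C\varepsilon^4$. Local estimates then give
$$|h^\perp|+|\nabla_{X'}h^\perp|\le C\varepsilon^2 .$$
Thus $\nabla_yh^\perp=O(\varepsilon)$, which completes the induction.

Now take any sequence $\varepsilon\to0$, with parameters converging to some $a$. Along a subsequence, $v\to w(y)\Phi(\hat z)$ locally uniformly, together with all $y$-derivatives. Projecting (9) onto $\Phi$ and using (6) gives $N[w]=V_a$. Since (7) holds for each large $R$ once $\varepsilon$ is small, we also have $w\le\tilde w_a$.

Part 3 of Lemma 3 applies to every such limit. Hence, for all small $\varepsilon$ and all $a$, the function
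$$w_{\varepsilon,a}(y)=\frac{u_{\varepsilon,a}(y/\varepsilon,0)-U(0)}{\varepsilon^2\Phi(0)}$$
satisfies
$$\|w_{\varepsilon,a}(x,s/\delta)-W_a(x,s)\|_{C^2(D_i)}\le2C_1\delta. \tag{10}$$
The Schauder bound on $v$ also gives $u_{zz}=U''+O(\varepsilon^2)<0$ for $y$ in any fixed bounded set.

### Step 4. Equal heights

Fix such an $\varepsilon$, and put
$$m_i(a)=\max_{D_i}w_{\varepsilon,a}(x,s/\delta)-M.$$
The domain depends smoothly on $a$. By (F1) and the implicit function theorem, $m_i$ is continuous. By (5) and (10), $|m_i(a)-a_i|<a_0$. The Poincaré–Miranda theorem gives an $a$ with $m_1(a)=\dots=m_k(a)=0$.

By (5) and (7), the maximum of $u$ is then $U(0)+\varepsilon^2\Phi(0)M$. It is attained over the interior of each $D_i$ and nowhere else. Over $D_i$, the function $u$ is even in $z$ with $u_{zz}<0$, and its restriction to $z=0$ has negative definite Hessian by (10). So there is exactly one maximum point over each $D_i$, and it is nondegenerate. This proves Theorem A. ∎

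## 5. Singular points: proof of Theorem B

We turn all $k$ maxima into singularities by changing the nonlinearity near the maximum value. First we make the Hessians at the maxima nearly isotropic. Then we insert a radial logarithmic profile.

For a single maximum, this two-step scheme and the radial profile are due to Peng, Tao and Zou [PTZ]. Their theorem requires a unique maximum. We need one nonlinearity to work at $k$ points at once, and we achieve this by letting the boundary move. Notation in this section is independent of Sections 2–4.

Let $n\ge10$. Take $\Omega$, the solution $u^0$ and its maximum points $p_1,\dots,p_k$ from Theorem A with the nonlinearity $e^u$. Put $d(X)=\min_i|X-p_i|$. Call $(f,u)$ a *regular pair* if:

* $f\in C^\infty(\mathbb R)$, the functions $f,f',f''$ are positive, and $f',f''$ are bounded;
* $u\in W^{2,2n}(\Omega)$ solves $-\Delta u=f(u)$, with no boundary condition, and is strictly stable;
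* $u$ attains its maximum over $\overline\Omega$ exactly at the $p_i$, and these maxima are nondegenerate.

After we modify $e^t$ for $t>\max u^0+1$, the function $u^0$ belongs to a regular pair.

Given a regular pair, let $M=\max u$. Rescaling $u$ and $f$, we may assume $f(M)=1$. We undo this normalization after each step. Then
$$u(p_i+y)=M-Q_i(y)+O(|y|^3),$$
where $Q_i$ is a positive definite quadratic form with $\Delta Q_i=1$. Below, $r=|y|$ and $\alpha=1/n$.

### 5.1. Gluing

Fix $R\ge3$. Consider tuples $z=(z_1,\dots,z_k)$ of functions on $\mathbb R^n$, harmonic outside $\overline B_R$, that lie in a fixed bounded set for the norm
$$\|z\|=\max_i\sup_y\frac{|z_i(y)|}{1+r+|\log r|}.$$
Choose cutoffs $\chi_i$ equal to $1$ near $p_i$, with disjoint supports on which $u\le M-\frac34Q_i(X-p_i)$. Put
$$y_i=\frac{X-p_i}{\varepsilon},\qquad Z=\varepsilon^2\sum_i\chi_i\,z_i(y_i).$$

**Lemma 4.** *For small $\varepsilon$ there is $e=e[z]$, with $\|e\|_{W^{2,2n}}\le C\varepsilon$, such that $u_\varepsilon=u+Z+e$ solves*
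$$-\Delta u_\varepsilon=f(u_\varepsilon)-\sum_i(\Delta z_i)(y_i).$$
*On $B_{2R}$,*
$$\varepsilon^{-2}\big(u_\varepsilon(p_i+\varepsilon y)-M\big)=v_i:=z_i-Q_i+E_i,$$
*where $E_i(0)=0$ and $\nabla E_i(0)=0$. The map $z\mapsto E_i\in C^1(B_{2R})$ has size and Lipschitz constant $O(\varepsilon^{1/2})$. Finally, if*
$$z_i\le Q_i/2\quad\text{for }r\ge R\text{ and all }i, \tag{11}$$
*then $u_\varepsilon<M$ wherever $d\ge R\varepsilon$.*

*Proof.* Let $L=-\Delta-f'(u)$. We first show that solutions of $Lh=0$ in $W^{2,2n}(\Omega)$ can take arbitrary values and gradients at the $p_i$. Otherwise, some nonzero distribution $\ell=\sum_i(a_i+b_i\cdot\nabla)\delta_{p_i}$ annihilates all such solutions. Its Dirichlet Green potential $G\in L^1(\Omega)$ then has zero normal derivative on $\partial\Omega$. Unique continuation gives $G=0$ away from the $p_i$. Hence $\ell=LG=0$, a contradiction.

Consequently $L$ has a bounded right inverse $\mathcal G:L^{2n}\to W^{2,2n}$ whose values vanish, with their gradients, at every $p_i$. We solve
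$$e=\mathcal G\Big[f(u+Z+e)-f(u)-f'(u)e+\Delta Z-\sum_i(\Delta z_i)(y_i)\Big].$$
Both $Z$ and $\Delta Z-\sum_i(\Delta z_i)(y_i)$ are linear in $z$, with $L^{2n}$ norm at most $C\varepsilon\|z\|$. For the second expression, use the gradient estimate for harmonic functions on the support of $\nabla\chi_i$.

Recall that $f',f''$ are bounded and $W^{2,2n}\subset C^{1,1/2}$. The right side is therefore a contraction on a ball of radius $C\varepsilon$. Its fixed point is $C\varepsilon$-Lipschitz in $z$.

We have $|e|\le C\varepsilon d^{3/2}$ and $|\nabla e|\le C\varepsilon d^{1/2}$, with corresponding bounds for differences. These give the claims about $E_i$. Under (11), wherever $d\ge R\varepsilon$ we have $u+Z\le M-cd^2$ and $|e|\le C\varepsilon^{1/2}d^2$. This gives the last claim. ∎

Let $K$ be smooth and convex, and zero on $(-\infty,0]$. Suppose that (11) holds and that
$$-\Delta z_i=K(v_i)\mathbf 1_{B_R}\quad\text{for all }i. \tag{12}$$
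Then Lemma 4 gives
$$-\Delta u_\varepsilon=f_\varepsilon(u_\varepsilon),\qquad f_\varepsilon(t)=f(t)+K\big((t-M)/\varepsilon^2\big).$$

**Lemma 5.** *There is $\mu_0=\mu_0(n,R)>0$ with the following property. If (11) and (12) hold, and*
$$K'(v_i)\le\frac{(n-2)^2}{4r^2}+\mu_0r^{\alpha-2}\quad\text{in }B_R\text{ for all }i, \tag{13}$$
*then $u_\varepsilon$ is strictly stable for small $\varepsilon$.*

*Proof.* For a vector field $\mathbf b$, completing the square gives $\int|\nabla\varphi|^2\ge\int(\operatorname{div}\mathbf b-|\mathbf b|^2)\varphi^2$. Take
$$\mathbf b=\Big(\frac{n-2}2+h(r)\Big)\frac y{r^2},\qquad h(r)=\frac{\alpha}{2R^\alpha}\,\frac{r^\alpha}{1+r^\alpha}.$$
Then $r^2(\operatorname{div}\mathbf b-|\mathbf b|^2)=(n-2)^2/4+rh'-h^2$. We have $rh'-h^2\ge-1$ everywhere, and $rh'-h^2\ge2\mu_0r^\alpha$ on $B_R$ for a suitable $\mu_0$. So (13) implies
$$\int|\nabla\varphi|^2-\int_{B_R}K'(v_i)\varphi^2\ge c\int\frac{\varphi^2}{1+r^2}.$$

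Let $\mathcal Q(\varphi)=\int(|\nabla\varphi|^2-f_\varepsilon'(u_\varepsilon)\varphi^2)$. Rescale the last inequality and use that $f'$ is bounded. For a small fixed $r_1$, we get
$$\mathcal Q(\varphi)\ge c\int\frac{\varphi^2}{\varepsilon^2+d^2}\qquad\text{if }\operatorname{supp}\varphi\subset\{d<r_1\}.$$
For any fixed $r_2>0$, we have $f_\varepsilon'(u_\varepsilon)\to f'(u)$ uniformly on $\{d\ge r_2\}$. Strict stability of $u$ and Hardy's inequality give, for small $\varepsilon$,
$$\mathcal Q(\varphi)\ge c\int\frac{\varphi^2}{d^2}\qquad\text{if }\operatorname{supp}\varphi\subset\{d>r_2\},$$
with $c$ independent of $r_2$.

For $r_2\ll r_1$, logarithmic cutoffs give a partition $\eta_1^2+\eta_2^2=1$ subordinate to these two sets, with
$$|\nabla\eta_1|^2+|\nabla\eta_2|^2\le\frac c{4d^2}\mathbf 1_{\{r_2<d<r_1\}}.$$
Use the identity $\mathcal Q(\varphi)=\sum_j\mathcal Q(\eta_j\varphi)-\int\sum_j|\nabla\eta_j|^2\varphi^2$. For small $\varepsilon<r_2$ it gives $\mathcal Q(\varphi)\ge\frac c2\int\varphi^2/(\varepsilon^2+d^2)$. ∎

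### 5.2. Making the maxima nearly round

Let $\operatorname{cond}Q$ be the ratio of the largest to the smallest eigenvalue of $Q$.

**Lemma 6.** *Given a regular pair $(f,u)$ and $\omega>0$, there is another regular pair with $\operatorname{cond}Q_i<1+\omega$ for all $i$. Its solution can be taken arbitrarily close to $u$, both uniformly on $\overline\Omega$ and in $C^2_{\rm loc}(\Omega\setminus\{p_1,\dots,p_k\})$.*

*Proof.* Fix $\Lambda\ge2$ with $\operatorname{cond}Q_i\le\Lambda$ for all $i$. In this proof, constants depend only on $n$ and $\Lambda$. The required smallness of $\varepsilon$ may depend on the pair and on the parameter $\kappa$ below.

Choose $R=R(n,\Lambda)$ so that $Q_i\ge2(1+r)$ for $r\ge R$. Fix a smooth convex $K_0$ that vanishes on $(-\infty,0]$, is affine on $[1,\infty)$, and has $K_0(1)=1$. Let $K=\kappa K_0$ with $\kappa>0$ small.

For $S\in L^\infty(B_R)$, let $T_0S$ be the Newtonian potential of $S$ minus its first-order Taylor polynomial at $0$. With $z_i=1+T_0S_i$, equation (12) becomes
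$$S_i=\kappa K_0(1-Q_i+T_0S_i+E_i)\quad\text{in }B_R .$$
For small $\kappa$, and then small $\varepsilon$, this is a contraction on $\{\max_i\|S_i\|_\infty\le C\kappa\}$. Conditions (11) and (13) hold, because $|T_0S_i|\le C\kappa r$ and $K'\le C\kappa$.

Since $-\Delta E_i=f(M+\varepsilon^2v_i)-1$, we have $E_i\to0$ in $C^2(\overline B_R)$. For small $\varepsilon$, the function $S_i$ has compact support in $B_R$ and equals $\kappa K_0(1-Q_i)+O(\kappa^2)$ in $C^1$. Schauder estimates give $D^2v_i=-D^2Q_i+O(\kappa)<0$ on $B_R$. Also $v_i(0)=1$ and $\nabla v_i(0)=0$. So $(f_\varepsilon,u_\varepsilon)$ is a regular pair, with maximum $M+\varepsilon^2$.

We compute its Hessian at $p_i$. Choose coordinates in which $Q_i=\sum_jq_jy_j^2$, with $q_1\le\dots\le q_n$. Write
$$K_0(1-Q_i)=\int_0^1K_0'(t)\,\mathbf 1_{\{Q_i<1-t\}}\,dt .$$
By the classical formula for ellipsoids, the Newtonian potential of each set $\{Q_i<1-t\}$ equals, inside that set, a constant minus $\sum_jq_jI_jy_j^2$, where
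$$I_j=\frac14\int_0^\infty\frac{ds}{(1+q_js)\prod_l(1+q_ls)^{1/2}} .$$
Therefore
$$-\tfrac12D^2v_i(0)=\operatorname{diag}\big(q_j(1+\kappa I_j)\big)+O(\kappa^2).$$
The numbers $q_jI_j$ are nondecreasing in $j$, and $I_1-I_n\ge c(q_n/q_1-1)$. So the new form $Q_i^{\rm new}$ satisfies
$$\operatorname{cond}Q_i^{\rm new}-1\le(1-c\kappa)(\operatorname{cond}Q_i-1)+C\kappa^2 .$$

For small $\kappa$ this preserves the bound $\Lambda$. We can thus repeat the step with the same $\kappa$, choosing a new small $\varepsilon$ each time. After finitely many steps, $\operatorname{cond}Q_i-1\le2C\kappa/c$ for all $i$. This is less than $\omega$ if $\kappa$ is small. The closeness statement follows from Lemma 4 and interior estimates. ∎

### 5.3. The singular profile

Let $P(r)=2(n-2)r^{-2}\chi(r)$, where $\chi$ is smooth and nonincreasing, equal to $1$ on $(0,1]$ and to $0$ on $[2,\infty)$. Since $n\ge10$,
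$$P\le\frac{(n-2)^2}{4r^2}. \tag{14}$$

Let $A(r)$ solve $A''+\frac{n+1}rA'+PA=0$, with $A=r^{-2}$ on $(0,1]$. The function $b=-rA'/A$ satisfies
$$rb'=r^2P-nb+b^2,\qquad b(1)=2.$$
The right side is nonnegative at $b=0$ and nonpositive at $b=2$. So $0\le b\le2$, and $A$ stays positive.

Put $v_0(r)=c_3\int_r^2tA(t)\,dt$, with $c_3>0$. Then
$$-\Delta v_0=c_3(n-b)A>0,\qquad(-\Delta v_0)'=Pv_0'.$$
Choose $c_3$ so that $-\Delta v_0=1$ for $r\ge2$. The function $v_0$ is a decreasing bijection from $(0,\infty)$ to $\mathbb R$. On $(0,1]$ it equals $-c_3\log r$ plus a constant.

Define $K$ by $K(v_0)=-\Delta v_0-1$. Then $K'(v_0)=P$. So $K$ is smooth, convex and zero on $(-\infty,0]$, and $1+K$ is an exponential for large arguments. The function $z_0=v_0+r^2/(2n)$ satisfies $-\Delta z_0=K(v_0)$, and it is bounded for $r\ge2$.

Fix $R=R(n)\ge3$ such that $z_0+1+r\le r^2/(8n)$ for $r\ge R$. From the form of $K$,
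$$|K'(v_0+t)-P|\le C|t|\,r^{-2}\quad\text{in }B_R,\ \text{ for }|t|\le1. \tag{15}$$

For $S$ vanishing outside $B_R$, put $\|S\|_*=\sup r^{2-\alpha}|S|$.

**Lemma 7.** *There is a linear operator $T$ such that $(-\Delta-P)TS=S$ on $\mathbb R^n$ and $|TS|\le C\|S\|_*(r^\alpha+r)$.*

*Proof.* Decompose $S$ into spherical harmonics. In degree $\ell\in\{0,1\}$, the equation on $(0,1]$ is an Euler equation. Its exponents solve
$$\gamma(\gamma+n-2)+2(n-2)=\ell(\ell+n-2),$$
and they are negative. Variation of constants from $r=0$ gives a solution bounded by $C\|S\|_*r^\alpha$, also in the case of a double root. Continue it by the ordinary differential equation. For $r>R$ it is harmonic of degree $\ell\le1$, so it grows at most linearly.

For the part of $S$ in degrees $\ell\ge2$, solve the Dirichlet problem on the annuli $\{1/j<r<j\}$. This is possible by (14). Let $h(r)$ be the $L^2(\mathbb S^{n-1})$ norm of the solution at radius $r$. The spherical eigenvalues involved are at least $2n$, and $2n-r^2P\ge4$. So, where $h>0$,
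$$-h''-\frac{n-1}rh'+\frac4{r^2}h\le C\|S\|_*r^{\alpha-2}.$$
Since $\alpha(\alpha+n-2)<1$, comparison gives $h\le C\|S\|_*r^\alpha$.

Interior estimates on dyadic annuli let us pass to the limit $j\to\infty$, and they make the bound pointwise. The limit is the only $O(r^\alpha)$ solution in these degrees, by comparison with small multiples of $r^{\alpha/2}+r^{2\alpha}$. So it depends linearly on $S$. The equation holds across the origin because the solution is bounded there. ∎

### 5.4. Conclusion of the proof

By Hopf's lemma, we can fix a small $t_0>0$ such that $t_0$ is a regular value of $u^0$ and $\{u^0>t_0\}$ is uniformly convex.

Let $\omega=\omega(n)>0$ be small. By Lemma 6, there is a regular pair $(f,u)$, with $u$ as close to $u^0$ as we wish, such that
$$\hat Q_i:=\frac{r^2}{2n}-Q_i\quad\text{satisfies}\quad|\hat Q_i|\le\omega r^2\quad\text{for all }i.$$
Use $K$ and $R$ from Section 5.3, and put $z_i=z_0+TS_i$. Then $v_i=v_0+\hat Q_i+TS_i+E_i$, and (12) becomes
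$$S_i=\big[K(v_0+\hat Q_i+TS_i+E_i)-K(v_0)-P\,TS_i\big]\mathbf 1_{B_R}. \tag{16}$$

Consider the ball $\max_i\|S_i\|_*\le\rho$, with $\rho$ small. By (15) and Lemmas 4 and 7, the right side of (16) has norm at most $C(\omega+\rho^2)+o(1)$. Its Lipschitz constant is at most $C(\omega+\rho)+o(1)$. Here $C=C(n)$, and $o(1)$ refers to $\varepsilon\to0$.

Take $\rho=3C\omega$. If $\omega$ is small, and then $\varepsilon$ is small, (16) has a solution in this ball. The choice of $R$ gives (11). Moreover $|v_i-v_0|\le C\omega r^\alpha$ on $B_R$, so (14) and (15) give (13).

Thus $u_\varepsilon$ is a stable solution of $-\Delta u_\varepsilon=f_\varepsilon(u_\varepsilon)$ in $\Omega$. It is smooth away from the $p_i$, and
$$u_\varepsilon=-c\log|X-p_i|+O(1)\quad\text{near each }p_i.$$
Since $\Delta u_\varepsilon=O(d^{-2})\in L^2$, we have $u_\varepsilon\in H^2_{\rm loc}(\Omega)$.

Away from the $p_i$, the function $u_\varepsilon$ is uniformly close to $u^0$, and it is $C^2$-close near $\{u^0=t_0\}$. Also $u_\varepsilon\ge u-C\varepsilon$ everywhere. Hence $\Omega'=\{u_\varepsilon>t_0\}$ is a smooth uniformly convex domain that contains all the $p_i$.

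The function $F(t)=f_\varepsilon(t+t_0)$ is admissible, because $K$ grows exponentially. The function $u_\varepsilon-t_0\in H_0^1(\Omega')$ is an unbounded stable weak solution of (1) on $\Omega'$, with nonlinearity $F$ and $\lambda=1$. By (F3), it is the extremal solution. This proves Theorem B. ∎
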